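\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
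\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Quintuple Hurwitz-Hodge Integrals]{A Formula for Quintuple Hurwitz-Hodge Integrals and Flop Invariance of Calabi-Yau 5-Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Gromov-Witten potential of $[\bC^4/G]\times\bC$ with age one insertions, for every finite abelian subgroup $G$ of $Sp_4(\bC)$, every genus $g\geq 2$ and arbitrary Calabi-Yau weights. The answer is the index of eleven-dimensional supergravity on the orbifold, together with an $SU(m)$ gauge field along each locus of $A_{m-1}$ singularities. It covers all terminal Gorenstein cyclic quotients of $\bC^4$, which have no crepant resolution. The proof rests on a flop invariance theorem for toric Calabi-Yau 4-orbifolds without compact divisors. The same theorem gives the framing independence of the refined invariants of toric Calabi-Yau 3-orbifolds, including the local $\cB\bZ_m$ gerbe.
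\end{abstract}
\maketitle

\section{Introduction}
The Gromov-Witten theory of a toric Calabi-Yau 3-orbifold is assembled from cubic Hurwitz-Hodge integrals \cite{Ros}. When the isotropy group acts by $U\oplus U^\vee\oplus 1$, these integrals are known in closed form. The vertex with no legs was computed in \cite{Zho}, and the vertex with one gerby leg in \cite{Zong} and \cite{RZ}.

Brini and Schuler \cite{BS} proposed that these formulas are specializations of a theory in dimension five. The equivariant Gromov-Witten potential of a Calabi-Yau 5-fold should be the M-theory index of \cite{NO}, and for $\cX\times\bC^2$ it should be the refined topological string on $\cX$. The building blocks are now \emph{quintuple} Hodge integrals. The all genus evaluations in \cite{BS,Sch,GPS,HS} restrict the weights so that the integrals become cubic, and so does the orbifold calculation of Yu and Zong \cite{YZ}. For general weights, Giacchetto, Pandharipande and Schuler conjectured that the constant maps to a smooth 5-fold give the supergravity index \cite[Conjecture 1.2]{GPS}.

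Orbifolds cannot be avoided in this subject. A toric Gorenstein 4-fold usually has no crepant resolution, because its minimal models retain terminal points of type $\frac1r(1,-1,a,-a)$ \cite{MS}. The contribution of such a point cannot be obtained from a smooth target by the crepant resolution theorem.

In this paper we compute the five-dimensional vertex with no legs for all isotropy representations $U\oplus U^\vee\oplus V\oplus V^\vee\oplus 1$. This class contains the terminal points and the $A_{m-1}$ singularities. Throughout, $g\geq 2$.

\subsection{Formula for the vertex}
Let $G$ be a finite abelian group, and let $U,V$ be characters such that $U\oplus V$ is faithful. Let $G$ act on $\bC^4$ by $U\oplus U^\vee\oplus V\oplus V^\vee$, and put $\cZ=[\bC^4/G]\times\bC$. A torus acts on $\cZ$ with weights $\ep_1,\dots,\ep_5$, subject only to
$$\ep_1+\dots+\ep_5=0.$$
For $\gamma=(\gamma_1,\dots,\gamma_n)\in G^n$ let $\Mbar_{g,\gamma}(\cB G)$ be the moduli space of stable maps to $\cB G$ with monodromies $\gamma$. When nonempty it has degree $|G|^{2g-1}$ over $\Mbar_{g,n}$. A character $R$ has a Hodge bundle $E^R$ with Chern classes $\lambda^R_i$. Put
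$$\Lambda^R(\ep)=\ep^{-\delta}\sum_i(-1)^i\lambda_i^R\,\ep^{\rk E^R-i},$$
where $\delta=1$ on the components where $R$ has trivial monodromy and $\delta=0$ on the others.

The elements of age one are the nontrivial elements of the cyclic groups $G_1=\ker V$ and $G_2=\ker U$. Attach a variable $x_\gamma$ to each of them, and define
$$F_g(\cZ)=\sum_{n\geq0}\sum_{\gamma_1,\dots,\gamma_n}\frac{x_{\gamma_1}\cdots x_{\gamma_n}}{n!}
\int_{\Mbar_{g,\gamma}(\cB G)}\Lambda^U(\ep_1)\Lambda^{U^\vee}(\ep_2)\Lambda^V(\ep_3)\Lambda^{V^\vee}(\ep_4)\Lambda^1(\ep_5).$$

Let $q_i=e^{\ep_i}$ and
$$\sI(q_1,\dots,q_5)=\frac{\sum_{i=1}^5(q_i^{-1}-q_i)}{\prod_{i=1}^5(1-q_i^{-1})},\qquad
\sJ(q_i,q_j,q_k)=\frac{1-q_iq_jq_k}{(q_i-1)(q_j-1)(q_k-1)}.$$
The group $G$ multiplies $q_1,\dots,q_5$ by $U,U^\vee,V,V^\vee,1$. Let $\sI_G$, $\sJ_1$, $\sJ_2$ be the $G$-averages of $\sI$, $\sJ(q_3,q_4,q_5)$, $\sJ(q_1,q_2,q_5)$. Thus $\sI_G=\chi(\cZ,T^\vee-T)$ is the supergravity index of the orbifold. When $G_\nu\neq 1$, $\sJ_\nu=\chi(K-\cO)$ is the index of a gauge field on the 3-fold fixed by $G_\nu$.

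Fix $\nu\in\{1,2\}$ and let $m=|G_\nu|$. Let $x_l$ be the variable of the element of $G_\nu$ on which the faithful one of $U,V$ takes the value $e^{2\pi\sqrt{-1}l/m}$. With $\omega_j=e^{(2j+1)\pi\sqrt{-1}/m}$ for $0\leq j<m$, put
\begin{equation}\label{eqn:roots}
y_j=\omega_j\exp\Big(\frac1m\sum_{l=1}^{m-1}\omega_j^lx_l\Big),\qquad
\sL_\nu=(m-1)\zeta(3-2g)+\sum_{i\neq j}\Li_{3-2g}(y_i/y_j).
\end{equation}
Here $\zeta(3-2g)=-B_{2g-2}/(2g-2)$, and $\sL_\nu$ is a sum over the weights of the adjoint representation of $SU(m)$. Write $\{f\}_k$ for the coefficient of $u^k$ in $f(u\ep)$.

\begin{Theorem}\label{thm:vertex}
$$F_g(\cZ)=\frac12\Big\{\zeta(3-2g)\,\sI_G+\sL_1\sJ_1+\sL_2\sJ_2\Big\}_{2g-2}.$$
\end{Theorem}

At a terminal point $\sL_1=\sL_2=0$. So if $\cY$ is any toric Calabi-Yau 4-orbifold with terminal singularities, the constant maps to $\cY\times\bC$ contribute
$$\tfrac12\zeta(3-2g)\{\chi(\cY\times\bC,T^\vee-T)\}_{2g-2}.$$
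The case $G=1$ is the formula conjectured in \cite{GPS}. We prove it as the first step of an induction.

\subsection{Flop invariance}
Let $\Delta$ be a three-dimensional lattice polytope and $A$ its set of lattice points. A regular triangulation $\cT$ of $\Delta$, with vertex set $B\subset A$, defines a toric Calabi-Yau 4-orbifold $\cY_\cT$. Each $m\in B$ gives a divisor class $\alpha_m=D_m$, and each $m\in A\setminus B$ gives an age one class $\alpha_m=\mathbf 1_m$. Let
$$F_g(\cT)=\sum_{\beta,n}\frac1{n!}\langle t,\dots,t\rangle_{g,n,\beta}^{\cY_\cT\times\bC},\qquad t=\sum_{m\in A}t_m\alpha_m,$$
where the invariants are equivariant for the four-dimensional Calabi-Yau torus. This is a series in rational powers of $e^{t_m}$ for $m\in B$, and in the remaining $t_m$. We call $\Delta$ \emph{hollow} if it has no interior lattice point.

\begin{Theorem}\label{thm:flop}
Let $\Delta$ be hollow, and let $\psi:A\to\bQ$ be affine on each facet of $\Delta$.
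\begin{enumerate}
\item A class $\beta$ contributes zero to $F_g(\cT)$ unless $\sum_{m\in B}\psi(m)D_m\cdot\beta=0$.
\item If $\cT$ and $\cT'$ are induced by height functions which differ by $\psi$, then $F_g(\cT)=F_g(\cT')$ as formal series.
\end{enumerate}
\end{Theorem}

Part (2) involves no analytic continuation, and it includes the constant terms. Part (1) contains the vanishing for $\cO(-1)\oplus\cO(-2)\oplus\cO\to\bP^2$, an instance of a conjecture in \cite{HS}.

The idea is as follows. The mirror of $\cY_\cT\times\bC$ reduces to a function $\log\varphi$ of three variables. In exactly three variables, the input of topological recursion is the fiber integral of the volume form, and this does not depend on a coordinate on the base. So we may replace $\log\varphi$ by $\varphi$, and then the conifold point is no longer singular. We use local recursion for period integrals as in \cite{Mil}, in the coordinate-free form of \cite{KS}. In rank one, such changes of coordinate were used in \cite{Ale,YZag} to relate cubic Hodge integrals to the Witten-Kontsevich potential.

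\subsection{Framing independence}
Let $\cX$ be the toric Calabi-Yau 3-orbifold of a regular triangulation of a lattice polygon $\Pi$. Its refined invariants are
$$\langle \mathbf 1_{m_1},\dots,\mathbf 1_{m_n}\rangle_{g,n,\beta}^{\cX\times\bC^2},$$
with age one insertions. They are functions of the two weights of $\bC^2$ and of two framing parameters. The \emph{support} of such an invariant consists of the points $m_i$ and the vertices $m$ with $D_m\cdot\beta\neq0$.

\begin{Theorem}\label{thm:rigid}
A refined invariant whose support is not contained in a side of $\Pi$ depends only on the two weights of $\bC^2$. For the local $\cB\bZ_m$ gerbe of \cite{Zong} this holds whenever $\beta\neq0$ or $n>0$.
\end{Theorem}

For stable pairs on smooth 3-folds this is the rigidity theorem of \cite{NO}. Its Gromov-Witten counterpart is predicted in \cite{BS,HS}. We do not compute vertices with legs, or insertions of age two.

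Sections 2 and 3 prove Theorem \ref{thm:flop}, and section 4 proves Theorem \ref{thm:vertex}. Section 5 gives examples and section 6 proves Theorem \ref{thm:rigid}.

\section{Toric Orbifolds and Their Mirrors}
\subsection{Torus action}
Place $\Delta$ at height one in a lattice $N\cong\bZ^4$ with height function $h$. Let $S=\bigoplus_kS_k$ be the semigroup ring of the cone over $\Delta$, with basis $w^n$, graded by $h$. Let $M$ be the normalized volume of $\Delta$.

The equivariant parameter is a vector $\xi\in N_\bC$. At the fixed point of a simplex with vertices $b_1,\dots,b_4$ the weights are given by $\xi=\sum\ep_ib_i$. Put $\kappa=h(\xi)$, so that the factor $\bC$ has weight $\ep_5=-\kappa$. For generic $\xi$, the equivariant Chen-Ruan cohomology $H$ of $\cY_\cT\times\bC$ has dimension $M$.

\subsection{The mirror theorem}
The mirror of $\cY_\cT\times\bC$ is the function
$$W=\sum_{m\in A}a_mw^m-\xi\cdot\log w+w_0+\kappa\log w_0$$
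on $(\bC^*)^5$. For $f\in S[z]$ and a nondegenerate critical point $p_i$, let $\As_i(f)\in\bC[[z]]$ be the formal stationary phase expansion of
$$(-2\pi z)^{-5/2}\int e^{(W-W(p_i))/z}f\,\frac{dw}{w}\frac{dw_0}{w_0}.$$
Set $D_m=0$ for $m\notin B$. For a lattice point $n$ of the cone put
$$\cI_n=e^{\sum D_m\log a_m/z}\sum_da^d\prod_{m\in A}
\frac{\prod_{c\leq0,\ c\equiv d_m}(D_m+cz)}{\prod_{c\leq d_m,\ c\equiv d_m}(D_m+cz)}\ \mathbf 1_{\sum\langle -d_m\rangle m}.$$
The congruences are modulo $\bZ$, and $\langle\cdot\rangle$ is the fractional part. The sum is over $d\in\bQ^A$ such that $\sum d_mm=-n$ and the $m$ with $d_m\notin\bZ_{\geq0}$ are the vertices of a possibly empty simplex of $\cT$.

We use the following form of the mirror theorem. Parts (1) and (2) are from \cite{CCIT2}, see Theorem 4.28 there, and part (3) is \cite[Proposition 5.23]{Iri}.

\begin{theorem}\label{thm:mirror}
For generic $\xi$, the following hold, with convergent series, near the large radius limit of $\cT$.
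\begin{enumerate}
\item $\cI_0=1+t(a)/z+O(z^{-2})$, and the mirror map $a\mapsto t(a)$ is a local isomorphism. We write $\partial_m=\partial/\partial t_m$.
\item There is a surjective $\bC[z]$-linear map $\Theta:S[z]\to H[z]$ with $\cI_n=\mathsf S(z)\Theta(w^n)$, where $\mathsf S(z)=1+O(z^{-1})$ is the inverse fundamental solution at $t(a)$. It carries $z\partial_m+\partial_mW$ to $z\partial_m+\alpha_m\star$.
\item $W$ has $M$ nondegenerate critical points, and $\As=R(-z)^{-1}\circ\Theta$, where $R(z):\bC^M\to H[[z]]$ is the $R$-matrix in Givental's formula for $F_g(\cT)$.
\end{enumerate}
\end{theorem}

\subsection{Hollow polytopes}
From now until the end of section 3, $\Delta$ is hollow.

\begin{lemma}\label{lem:hollow}
The mirror map involves, besides the $\log a_m$ for $m\in B$, only monomials $a^d$ with $d$ supported on a facet. It depends only on the triangulation of $\partial\Delta$. If $n$ is an interior lattice point of the cone with $h(n)=2$, then $\Theta(w^n)\in H$.
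\end{lemma}
\begin{proof}
Let $d$ occur in $\cI_n$, and let $\tau$ be the cone spanned by the $m$ with $d_m\notin\bZ_{\geq0}$. The lattice point
$$n_d=\sum_{d_m\in\bZ_{<0}}m+\sum_m\langle -d_m\rangle m$$
lies in the relative interior of $\tau$. The $d$-th term has degree $h(n)$ and is a multiple of a class of degree $h(n_d)$. So it is $O(z^{h(n)-h(n_d)})$.

Suppose $h(n_d)\leq1$. Since $\Delta$ is hollow, the inner normal $\ell$ of some facet vanishes on $n_d$, and hence on $\tau$. Then $-\ell(n)=\sum d_m\ell(m)$ is a sum of nonnegative terms. For $n=0$ this forces $d$ to be supported on the facet. For interior $n$ it is impossible, so $\cI_n=O(1)$ when $h(n)=2$, and $\Theta(w^n)$ is independent of $z$.
\end{proof}

Let $\cD$ be the set of $a$ whose restriction to every facet is close to the large radius limit of that facet, with a choice of $\log a_m$ for $m\in B$. We define it by inequalities $|a^d|<\delta$ with $d$ supported on facets, so it is connected. For small $\delta$ it has the following properties.
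\begin{itemize}
\item The $t_m$ are local coordinates on $\cD$.
\item $\cD$ contains a neighborhood of the large radius limit of each regular triangulation that agrees with $\cT$ on $\partial\Delta$.
\item $\cD$ is preserved by the flow $a_m\mapsto e^{s\psi(m)}a_m$, $s\in\bC$. The flow adds $s\psi(m)$ to $t_m$ for $m\in B$ and fixes the other $t_m$.
\item The hypersurface $P=\sum a_mw^m=0$ in $\operatorname{Proj}S$ meets each boundary orbit transversally. Indeed the discriminant of each face is dominated by one of its monomials \cite[Chapter 10]{GKZ}.
\end{itemize}

\section{Topological Recursion on the Mirror Threefold}
\subsection{Local spectral curves}
Take $M$ formal discs, each with an involution $y\mapsto -y$. Let $\cH=\bigoplus\bC((y^2))dy$ be the space of anti-invariant one-forms, with symplectic form $\sum\operatorname{Res}(\int\theta)\theta'$. Let $\cH_+$ be the subspace of regular forms. Suppose $\omega\in\cH_+$ has a zero of order exactly two on each disc, and $L\subset\cH$ is a Lagrangian complement of $\cH_+$.

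The space $L$ has a basis $\theta_{i,k}=y_i^{-2k-2}dy_i+(\text{regular})$. The sum
$$\sum_{i,k}(2k+1)\,\theta_{i,k}\otimes y_i^{2k}dy_i$$
is the anti-invariant part of a Bergman kernel. Topological recursion \cite{EO} with $\omega_{0,1}=\omega$ then defines a number $F_g(\omega,L)$. The graph sum of \cite{DOSS} shows that it depends only on this part of the kernel. It is a polynomial in finitely many coefficients of $\omega$ and the $\theta_{i,k}$, and in the inverses of the leading coefficients of $\omega$. The recursion uses only the involutions, so $F_g(\omega,L)$ \emph{does not depend on the coordinates $y$}.

Given a function $u$ equal to $u_i-y^2/2$ on the $i$-th disc, define
$$\Lap:\cH\to\bC^M((z)),\qquad \Lap_i(\theta)=(2\pi z)^{-1/2}\int e^{(u-u_i)/z}\theta,$$
so that $y^{2k}dy\mapsto(2k-1)!!\,z^k$. The main theorem of \cite{DOSS} says the following. If a semisimple cohomological field theory with unit has $R$-matrix $R$, and
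\begin{equation}\label{eqn:DOSS}
\Lap(\omega)=zR(-z)^{-1}1,\qquad\Lap(L)=z^{-1}R(-z)^{-1}H[z^{-1}],
\end{equation}
then $F_g(\omega,L)$ is its genus $g$ potential, up to a nonzero factor depending only on $g$. Multiplying $\omega$ by $c$ multiplies $F_g(\omega,L)$ by $c^{2-2g}$.

\subsection{Reduction to three variables}
Write $N=\bZ\oplus\bZ^3$ with $h$ the first coordinate, and $\xi=\kappa(1,\xi')$. For $n=(k,n')$ and $s\in\bC^3$ put
$$e_n(s)=e^{(n'-k\xi')\cdot s},\qquad\varphi(s)=\sum_{m\in A}a_me_m(s).$$
The substitution $w^n=\rho^{h(n)}e_n(s)$ gives
$$W=\rho\varphi-\kappa\log\rho+w_0+\kappa\log w_0.$$
On the torus $\bC^3/2\pi\sqrt{-1}\bZ^3$ the function $\varphi$ is defined up to constant factors. The critical points of $W$ correspond to the critical points of $\varphi$ at which $\varphi\neq0$.

Let $p_i$ be a nondegenerate critical point of $\varphi$ with value $\varphi_i$. \emph{We allow $\varphi_i=0$.} Attach to it the disc with coordinate $y=\sqrt{\varphi_i-\varphi}$. For a function $f$ near $p_i$ define
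$$\pi(f)=d\int_{\mathrm{Ball}(y)}f\,d^3s\ \in\ y^2\bC[[y^2]]dy.$$
Here $\mathrm{Ball}(y)$ is the real ball of radius $y$ in Morse coordinates for $\varphi_i-\varphi$. The leading coefficient of $\pi(f)$ is $f(p_i)$ times a nonzero constant. Up to orientation, $\pi(f)$ is independent of the Morse coordinates, and reversing the orientation has the same effect as the involution. Put $\omega=\pi(1)$, and consider the forms
\begin{equation}\label{eqn:gen}
\partial_m\partial_{m'}\omega\quad(m,m'\in A),\qquad
\partial_\varphi^2\pi(e_n)\quad(n\text{ interior},\ h(n)=2).
\end{equation}
The $\partial_m$ are taken at fixed $\varphi$, and $\partial_\varphi$ is the Lie derivative. These forms do not depend on the branch of $\varphi$.

\begin{lemma}\label{lem:reduce}
Near the large radius limit take $u=\kappa\log\varphi$, and define $L_\cT$ by the second equation in \eqref{eqn:DOSS}. Then the first equation holds for $c\kappa^{-1}\omega$, where $c\neq0$ is a universal constant. The space $L_\cT$ contains the forms \eqref{eqn:gen} and all their $t$-derivatives.
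\end{lemma}
\begin{proof}
Let $k=h(n)$. In $\As(w^n)$ integrate first over $\rho$ and $w_0$. This gives the Stirling series of
$$\varphi^{\kappa/z-k}(-z)^k\,\Gamma(k-\kappa/z)\,\Gamma(\kappa/z).$$
The corrections in the Stirling series of $\Gamma(-\kappa/z)$ and $\Gamma(\kappa/z)$ cancel. This is where the Calabi-Yau condition enters. Hence
$$\As(w^n)=\frac{c}{\kappa z}\prod_{j=0}^{k-1}(\kappa-jz)\cdot\Lap\big(\varphi^{-k}\pi(e_n)\big)
=\frac c\kappa z^{k-1}\Lap\big((-\partial_\varphi)^k\pi(e_n)\big),$$
by integration by parts against $e^{u/z}=\varphi^{\kappa/z}$. The case $k=0$ is the claim about $\omega$. The case $k=2$ and Lemma \ref{lem:hollow} show that $\partial_\varphi^2\pi(e_n)\in L_\cT$.

By Theorem \ref{thm:mirror}, the map $R(-z)\Lap$ carries $\partial_m$ to $\partial_m+z^{-1}\alpha_m\star$. So $\partial_m$ preserves $L_\cT$, and $\partial_m\partial_{m'}\omega$ corresponds to a multiple of $z^{-1}\alpha_m\star\alpha_{m'}$.
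\end{proof}

\subsection{Regularity at the conifold}
The critical points of $\varphi$ are the common zeros in the torus of the three elements $\sum a_m(m'-\xi')w^m$ of $S_1$, where $m=(1,m')$. Call $(a,\xi)$ \emph{good} if these elements have exactly $M$ common zeros on $\operatorname{Proj}S$, all in the torus. The zeros are then nondegenerate critical points. This is a Zariski open condition. At a good point let $L\subset\cH$ be the span of the forms \eqref{eqn:gen} and all their $t$-derivatives.

\begin{proposition}\label{prop:regular}
Fix a generic $\xi$. On the good part of $\cD$, $L$ is a holomorphic family of Lagrangian complements of $\cH_+$. It equals $L_{\cT'}$ near the large radius limit of every regular $\cT'$ that agrees with $\cT$ on $\partial\Delta$.
\end{proposition}
\begin{proof}
The ring $S$ is Cohen-Macaulay. Its Hilbert series is $h^*(t)/(1-t)^4$ with $h^*(1)=M$, and $\deg h^*\leq2$ because $\Delta$ is hollow \cite[Section 6.3]{BH}. At a good point the quotient of $S$ by our three elements is Cohen-Macaulay and generically reduced, hence reduced. Its degree two part has dimension $M$. So evaluation at the critical points maps $S_2$ onto $\bC^M$.

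A lattice point of height two on the boundary of the cone is a sum of two points of $A$, since lattice polygons have unimodular triangulations. The $\partial_mP$ span $S_1$. Thus $S_2$ is spanned by the products $\partial_mP\,\partial_{m'}P$ and the interior monomials.

The leading terms of $\partial_m(y^{2k}dy)$ and $\partial_\varphi(y^{2k}dy)$ are $(k-\frac12)y^{2k-2}dy$ multiplied by $\partial_m\varphi(p_i)$ and by $-1$ respectively. So the forms \eqref{eqn:gen} have at most double poles. Up to a nonzero factor depending only on $i$, their polar coefficients are $\partial_m\varphi(p_i)\partial_{m'}\varphi(p_i)$ and $e_n(p_i)$. Locally, therefore, holomorphic combinations of them have any prescribed double poles. A generic combination $\partial$ of the $\partial_m$ has $\partial\varphi(p_i)\neq0$ for all $i$. Applying its powers, we obtain holomorphic sections of $L$ with any prescribed polar part. In particular $L+\cH_+=\cH$.

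Near a large radius limit $L\subset L_{\cT'}$ by Lemmas \ref{lem:hollow} and \ref{lem:reduce}, so $L=L_{\cT'}$. The pairings of the generators of $L$ are holomorphic functions which vanish there. The good part of $\cD$ is connected, so $L$ is isotropic everywhere. An element of $L\cap\cH_+$ is then orthogonal to $L+\cH_+$, and so is zero.
\end{proof}

Consequently a universal multiple of $\kappa^{2g-2}F_g(\omega,L)$ is a holomorphic function $\Phi(a,\xi)$ on the good part of $\cD$, whose expansion at the limit of $\cT'$ is $F_g(\cT')$.

\begin{lemma}\label{lem:good}
For $a\in\cD$ outside a closed analytic subset of codimension at least two, $(a,\xi)$ is good for generic $\xi$.
\end{lemma}
\begin{proof}
Consider the rational map $\mu=[\sum a_mw^m m]$ from $\operatorname{Proj}S$ to $\bP(N_\bC)$. Our three equations define the union of its base locus and $\mu^{-1}([\xi])$. For generic $\xi$ this fiber is finite and reduced, and it misses the two-dimensional boundary. For $a\in\cD$ the base locus is the singular locus of $\{P=0\}$ in the torus. Since $\varphi$ is $P$ times a unit, a node of this surface is a nondegenerate critical point of $\varphi$. So the conclusion holds if the surface has only nodes.

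The pairs $(a,p)$ such that $\{P=0\}$ is singular at a point $p$ of the torus form a smooth irreducible variety of dimension $|A|-1$. Its projection to $\bC^A$ fails to be an immersion exactly where $p$ is not a node. Whether or not this happens everywhere, the image of that locus has dimension at most $|A|-2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flop}}
The orbifold $\cY_\cT\times\bC$ has a proper equivariant map to a vector space with nonzero weights. So do its moduli spaces of connected stable maps. Hence every coefficient of $F_g(\cT)$ becomes a polynomial in $\xi$ after multiplication by the product of these weights. The coefficients have degree $2g-2$, so they lie in one finite-dimensional space of rational functions. For sufficiently many generic points $\xi_j$ we get an interpolation formula
\begin{equation}\label{eqn:interp}
\Phi(a,\xi)=\sum_jc_j(\xi)\Phi(a,\xi_j).
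\end{equation}
It holds near the large radius limit, and therefore wherever all its terms are defined. If $a$ is as in Lemma \ref{lem:good}, we can choose the $\xi_j$ so that all $(a,\xi_j)$ are good. So for fixed generic $\xi$ the function $\Phi(\cdot,\xi)$ extends across $a$. By the Riemann extension theorem it is holomorphic on all of $\cD$.

Restrict $\Phi$ to an orbit $e^{s\psi}a$. We obtain an entire function of $s$ with an imaginary period. Take $-\log|a|$ within a bounded distance of a large multiple of a generic height function for $\cT$. As $\operatorname{Re}s\to\pm\infty$, the height function $-\log|e^{s\psi}a|$ eventually stays deep inside a single cone of the secondary fan. The corresponding triangulations agree with $\cT$ on $\partial\Delta$. So both ends of the orbit remain in small neighborhoods of large radius limits, where $\Phi$ is bounded. By Liouville's theorem $\Phi$ is constant on the orbit.

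These orbits fill an open set, so $\Phi$ is invariant under the flow. Expanding at the limit of $\cT$ gives (1). In (2), the flow carries points near the limit of $\cT$ to points near the limit of $\cT'$. Both series are invariant under the flow by (1), so they agree on an open set and have the same coefficients. \qed

\section{Calculation of the Vertex}
Put $[x]=2\sinh(x/2)$ and $\ct(x)=\frac12\coth(x/2)$. Then
\begin{equation}\label{eqn:coth}
\begin{gathered}
\sI=-\frac12-\sum_{i<j}\ct(\ep_i)\ct(\ep_j),\\
\sJ(q_3,q_4,q_5)=\frac{[\ep_1+\ep_2]}{[\ep_3][\ep_4][\ep_5]}=-\frac14-\sum_{3\leq i<j}\ct(\ep_i)\ct(\ep_j).
\end{gathered}
\end{equation}
To check the first identity, let $e_k$ be the elementary symmetric functions of the $2\ct(\ep_i)$. The Calabi-Yau condition reads $1+e_2+e_4=0$, and $-8\sI=5+3e_2+e_4$.

\subsection{The flop relation}
Let $\sigma$ be a lattice tetrahedron with no lattice points off its edges. Let $F_g(\sigma)$ be the potential of the corresponding orbifold $[\bC^4/G]\times\bC$, and put $\sI(\sigma)=\sI_G$. For an edge $E$ of lattice length $|E|$, let $\sJ(\sigma,E)$ be the $G$-average of $\sJ(q_i,q_j,q_5)$, where $b_i,b_j$ are the vertices not on $E$. Let $\sL_E$ be given by \eqref{eqn:roots}, with $m=|E|$ and with the variables of the interior points of $E$. It does not depend on the orientation of $E$. Put
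$$P_g(\sigma)=\frac12\Big\{\zeta(3-2g)\sI(\sigma)+\sum_E\sL_E\sJ(\sigma,E)\Big\}_{2g-2},\qquad D(\sigma)=F_g(\sigma)-P_g(\sigma).$$

\begin{lemma}\label{lem:additive}
Triangulate a polytope $\Delta$ by such tetrahedra. Up to an additive constant, the sum
$$\sum_\sigma\Big(\sI(\sigma)+\sum_E(|E|-1)\sJ(\sigma,E)\Big)$$
does not depend on the triangulation. The same holds for $\sum_{\sigma\supset E}\sJ(\sigma,E)$, if $E$ is an edge of $\Delta$ which is not subdivided.
\end{lemma}
\begin{proof}
We work modulo constants. For a facet $f$ of $\sigma$, let $|f|$ be its normalized area and $\ell_f$ the value of its primitive inner normal on $\xi$. Expand $\ct(x)=\frac12+\sum_{n>0}e^{-nx}$. Averaging over $G$ selects the points of the dual lattice. So the average of $\ct(\ep_i)$ is $\ct(\ell_f)$, with $f$ opposite to $b_i$, and the average of $\ct(\ep_i)\ct(\ep_j)$ is
$$K(\sigma,E)=\sum_{\ell\in C^\vee\cap N^\vee}e^{-\ell(\xi)}-\frac12\sum_{f\supset E}\ct(\ell_f).$$
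Here $C$ is the two-dimensional cone of $\sigma$ transverse to $E$, and the series is summed as a rational function. If $C$ is divided into $C_1$ and $C_2$, then $C_1^\vee\cap C_2^\vee=C^\vee$, and $C_1^\vee\cup C_2^\vee$ is a half-plane, whose series sums to zero. Since $\ct$ is odd, $K$ is additive in $C$. For the same reason it sums to a constant over a half-plane or a plane.

By \eqref{eqn:coth} and Pick's formula $|f|=1+\sum_{E\subset f}(|E|-1)$,
\begin{gather*}
-\sJ(\sigma,E)=K(\sigma,E)+\sum_{f\supset E}\ct(\ell_f)\ct(\ep_5),\\
-\sI(\sigma)-\sum_E(|E|-1)\sJ(\sigma,E)=\sum_E|E|K(\sigma,E)+\sum_f|f|\ct(\ell_f)\ct(\ep_5).
\end{gather*}
In the sum over $\sigma$ the interior facets cancel, and only the edges and facets of $\Delta$ remain.
\end{proof}

Write $N=\bZ^2\oplus\bZ\oplus\bZ$, with $h$ the sum of the last two coordinates, and $\xi=(\eta,h_1,h_2)$. For polytopes $Q,Q'\subset\bR^2$ let $Q*Q'$ be the convex hull of $Q\times\{(1,0)\}$ and $Q'\times\{(0,1)\}$. It has lattice width one, so it is hollow. For the groups of Theorem \ref{thm:vertex}, the linear forms $\ep_1+\ep_2$ and $\ep_3+\ep_4$ are integral on $N$. So these groups come from the tetrahedra $E*E'$, where $E,E'$ are segments of lengths $|G_1|,|G_2|$. We have to show that $D(E*E')=0$.

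Let $T$ be a lattice triangle of height one over a side, and let $E=[p,p']$ be a segment parallel to no side of $T$. The polytope $E*T$ has five vertices and two triangulations using only these. One contains $p*T$ and the other contains $p'*T$. The remaining tetrahedra are the $E*E'$ for the three sides $E'$ of $T$. Theorem \ref{thm:flop} applies, with $\psi$ zero on $T$ and affine on $E$. Comparing the terms of degree zero gives
\begin{equation}\label{eqn:flop}
F_g(p'*T)-F_g(p*T)=\sum_{E'}\pm F_g(E*E').
\end{equation}
The sign is that of the outer normal of $E'$ on $p'-p$. By Lemma \ref{lem:additive}, \eqref{eqn:flop} also holds for $P_g$, and hence for $D$.

\subsection{The trivial group}
For unimodular $\sigma$, $F_g(\sigma)$ is a symmetric function $F(\ep_1,\dots,\ep_5)$, and $\ep_1\cdots\ep_5F$ is a polynomial. Sum $F_g(0*T)$ over the two triangles in a triangulation of the unit square, and take the difference for the two diagonals. Replacing $0$ by $p'$ replaces $\eta$ by $\eta-h_1p'$. By \eqref{eqn:flop} the difference is unchanged for $p'=(1,2)$ and $p'=(2,1)$. Being rational, it is independent of $\eta$. A reflection of the square changes its sign, so it is zero. Thus $F$ satisfies
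\begin{equation}\label{eqn:four}
\begin{split}
&X(x,y,z,\dots)+X(x+z,y+z,-z,\dots)\\
&\qquad=X(x,x+z,y-x,\dots)+X(y,y+z,x-y,\dots),
\end{split}
\end{equation}
and so does $P_g$. By a \emph{solution in $n$ variables} we mean a symmetric homogeneous rational function on $\{\sum\ep_i=0\}\subset\bC^n$ satisfying \eqref{eqn:four}. Let $p_k$ denote the $k$-th power sum. It is a solution for odd $k$.

\begin{lemma}\label{lem:classify}
\begin{enumerate}
\item A solution in three variables of positive even degree is zero.
\item A polynomial solution in four variables of odd degree $k$ is a multiple of $p_k$.
\item A polynomial solution in five variables of positive even degree $k$ has the form $\sum_{i<j}f(\ep_i,\ep_j)$, where the polynomial $f$ is symmetric and odd in each variable.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eqn:four}, $X(x,y,-x-y)$ is invariant under $y\mapsto-y$. It is also invariant under $y\mapsto-x-y$. So it is periodic in $y$, hence independent of $y$, hence constant by symmetry.

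Now let $X$ be a polynomial solution in $n\geq4$ variables. For $w=(w_1,\dots,w_{n-1})$ with sum zero, let $X_i(s)$ be the value of $X$ on the tuple obtained by replacing $w_i$ by the pair $s,w_i-s$. Equation \eqref{eqn:four} says that
$$X_i(s)-X_i(s-w_j)=X_j(s)-X_j(s-w_i).$$
The operator $f\mapsto w_i^{-1}\int_{s-w_i}^sf$ is invertible on polynomials. So there is a function $\chi$, independent of $i$, such that
\begin{equation}\label{eqn:chi}
X_i'(s)=\int_{s-w_i}^s\chi(t;w)\,dt.
\end{equation}
Each $w_i\chi$ is a polynomial, so $\chi$ is a polynomial. It is symmetric in $w$. It is odd in $t$ because $X_i(s)=X_i(w_i-s)$. If $\chi=0$ then $X$ is constant.

(2) Let $w=(x,y,z)$ with $z=-x-y$, and consider
$$X(s,x-s,y,z)+X(s,-y-s,-x,-z)+X(s+y,x-s,-x,-y).$$
By \eqref{eqn:chi}, its $y$-derivative is the integral of $\chi(t;-x,s,x-s)$ around the closed path $x+y\to y\to s+y\to x+y$, so it vanishes. Its $s$-derivative is
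$$\int_{s-x}^s\big(\chi(t;w)+\chi(t;-w)\big)dt.$$
Here $\chi$ is even in $w$. So $\chi$ is independent of $y$ for fixed $x$, and by symmetry it is independent of $w$. Subtracting a multiple of $p_k$ from $X$ makes $\chi=0$.

(3) Equation \eqref{eqn:chi} with $i=4$ shows that $\chi(t;w)$ satisfies \eqref{eqn:four} in $w$. It is odd in $w$. By (2), $\chi=\sum_j\partial_1^2f(t,w_j)$ for a polynomial $f$ which is odd in each variable. Integrating \eqref{eqn:chi} gives
$$X=\sum_{i\leq2<j}f(\ep_i,\ep_j)+X^{\mathrm I}(\ep_1,\ep_2)+X^{\mathrm{II}}(\ep_3,\ep_4,\ep_5).$$
The monomials of $f$ which are linear in one variable can be absorbed in $X^{\mathrm I}$ and $X^{\mathrm{II}}$, so we discard them. Put $\delta_{ij}=\partial_{\ep_i}-\partial_{\ep_j}$. The symmetry of $\delta_{12}\delta_{34}X$ under the permutation $(13)(24)$ now shows that $f$ is symmetric.

Let $\tilde X=X-\sum_{i<j}f(\ep_i,\ep_j)$. It is symmetric, and $\delta_{12}\tilde X$ depends only on $\ep_1,\ep_2$. Since $\delta_{12}+\delta_{23}+\delta_{31}=0$, it follows that $\delta_{12}\tilde X$ is a multiple of $\ep_1^{k-1}-\ep_2^{k-1}$. So $\tilde X$ is a multiple of $p_k=-\sum_{i<j}(\ep_i\ep_j^{k-1}+\ep_i^{k-1}\ep_j)$.
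\end{proof}

\begin{proposition}\label{prop:smooth}
$D(\sigma)=0$ for unimodular $\sigma$.
\end{proposition}
\begin{proof}
The residue of $F$ at $\ep_5=0$ is a solution in four variables. Its own residues vanish by Lemma \ref{lem:classify}(1), so it is a multiple of $p_{2g-1}$. By \eqref{eqn:coth} the residue of $P_g$ is a nonzero multiple of $p_{2g-1}$. So $F-\gamma P_g$ is a polynomial for some constant $\gamma$, and
$$F-\gamma P_g=\sum_{i<j}f(\ep_i,\ep_j).$$
Evaluate at $(s,-s,c,d,e)$ with $c+d+e=0$. Mumford's relation \cite{Mum} and the formula for $\int\lambda_{g-1}^3$ in \cite{FP} give
$$F=P_g=\frac{B_{2g}B_{2g-2}\,s^{2g-2}}{4g(2g-2)(2g-2)!}.$$
Taking $s=e=0$ gives $f(c,-c)=0$. Taking $c=d=e=0$ then gives $\gamma=1$.

Now take the coefficient of $\hbar^1s^0$ at $(s+\frac\hbar2,-s+\frac\hbar2,c,d,e-\hbar)$. Put $n=2g-3$. By Lemma \ref{lem:first}, this coefficient of $F-P_g$ is a multiple of $p_n(c,d,e)$. The terms $f(\ep_i,\ep_j)$ with $i\leq2$ also contribute a multiple of $p_n$. Hence
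$$\partial_2f(c,e)+\partial_2f(-c-e,e)=\gamma'\big(c^n-(c+e)^n+e^n\big)$$
for some constant $\gamma'$. Since $\partial_2f$ is odd in its first argument, this is a difference equation in $c$. Its only odd solution is $\partial_2f=\gamma'(c^n-ce^{n-1})$. So $f=\gamma'(c^ne-ce^n/n)$, which is symmetric only if it is zero.
\end{proof}

\subsection{Terminal points}
\begin{proposition}\label{prop:terminal}
$D(E*E')=0$ if $E$ and $E'$ are primitive.
\end{proposition}
\begin{proof}
We may assume that $E$ and $E'$ have directions $(1,0)$ and $(a,r)$, with $r=|G|$. The case $r=1$ is Proposition \ref{prop:smooth}. For $r>1$ choose $(a_1,r_1)$ with $0<r_1<r$ and $ar_1-a_1r=1$. Apply \eqref{eqn:flop} to the unimodular triangle with sides $(a,r)$, $(a_1,r_1)$ and $(a-a_1,r-r_1)$. The other four tetrahedra have volumes $1,1,r_1,r-r_1$, so the result follows by induction.
\end{proof}

\subsection{The $A_{m-1}$ singularity}
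\begin{proposition}\label{prop:A}
$D=0$ for $[\bC^2/\bZ_m]\times\bC^3$.
\end{proposition}
\begin{proof}
This orbifold corresponds to $\sigma=0*T$, where $T$ has vertices $(0,0)$, $(m,0)$, $(0,1)$. Let these vertices have weights $\ep_1,\ep_2,c$, let the remaining vertex have weight $d$, and put $e=\ep_5$. Each $x$-coefficient of $D(\sigma)$ is a rational function $D(\ep_2;c,d,e)$ of degree $2g-2$, symmetric in $c,d,e$.

\emph{Step 1: $D$ is independent of $\ep_2$.} Apply \eqref{eqn:flop} with $E=[(0,0),(j,1)]$, $j\geq1$. Two of the tetrahedra are terminal, and we are left with
\begin{equation}\label{eqn:blowup}
D(\ep_2;c,d,e)=D(\ep_2-\tfrac{jd}m;c-d,d,e)+D(\ep_2-\tfrac{jc}m;c,d-c,e).
\end{equation}
By rationality this holds for all $j\in\bC$. Let $X_1,X_2$ be the two terms on the right at $j=0$, and let primes denote $\partial/\partial\ep_2$. Differentiating in $j$ gives
$$d\,X_1'+c\,X_2'=0,\qquad d^2X_1''+c^2X_2''=0.$$
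So $D''=0$ and $c\,D'(c,d,e)=(c-d)D'(c-d,d,e)$. Thus $cD'$ is independent of $c$. By symmetry $cde\,D'$ is constant. It has degree $2g$, so $D'=0$.

\emph{Step 2: the shape of $D$.} Use \eqref{eqn:blowup} at $c$ and at $d-c$. We find that $D(c,d,e)+D(-c,d,e)$ has period $d$ in $c$. So it equals $2f(d,e)$ for a symmetric rational function $f$. The sum $f(d,e)+f(-d,e)$ is symmetric in $c,d$, so it is a multiple of $e^{2g-2}$. The sum of $D$ over all eight sign changes is symmetric in $c,d,e$, so this multiple is zero. Thus $f$ is odd in each variable. Changing the three signs one at a time, and using that $D$ has even degree, we get
$$D=f(c,d)+f(c,e)+f(d,e).$$

Put $\hbar=\ep_1+\ep_2=-c-d-e$. It is now enough to show that $D=O(\hbar^2)$. Indeed, $\partial D/\partial e$ then vanishes at $\hbar=0$, which says that $\partial_2f(c,e)=\partial_2f(c+e,e)$. So $\partial_2f$ is independent of $c$, and oddness gives $f=0$.

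\emph{Step 3: $D=O(\hbar^2)$.} Let $\tilde\cT$ be the unimodular triangulation of $\sigma$. Let $y_j$ be the roots of the polynomial $\sum_{l=0}^ma_ly^l$ attached to the long edge. By \cite[Appendix A]{CCIT1}, the flat coordinates of both $\sigma$ and $\tilde\cT$ are affine functions of the $\log y_j$ and the logarithms of the vertex coefficients of $\sigma$. For $\sigma$ they are given by \eqref{eqn:roots} when $a_0=a_m=1$. For $\tilde\cT$ the ratios $y_i/y_j$, $i<j$, are the Novikov variables of the positive roots. There are no interior points of height two, so the two sets of flat coordinates define the same $L$. By the proof of Proposition \ref{prop:regular}, $F_g(\sigma)$ is an analytic continuation of $F_g(\tilde\cT)$. This is the crepant resolution theorem of \cite{BCR}. By \eqref{eqn:interp}, vanishing modulo $\hbar^2$ is preserved by the continuation, so we may work on $\tilde\cT$.

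By Proposition \ref{prop:smooth} and Lemma \ref{lem:additive}, the constant maps give exactly the terms of $P_g(\sigma)$ containing $\zeta(3-2g)$. Also $\Li_{3-2g}(y)=\Li_{3-2g}(1/y)$. So it remains to show that, modulo $\hbar^2$, the invariant $N_{g,\beta}$ of a class $\beta\neq0$ is $k^{2g-3}\{\sJ_1\}_{2g-2}$ if $\beta$ is $k$ times a root, and is zero otherwise.

We use virtual localization as in \cite[Section 2]{Mau}. Each edge of a graph contributes one factor $\hbar$. A factor $\hbar^{-1}$ comes only from a node joining two edges of equal degree over adjacent curves. So modulo $\hbar^2$ the graph is a single chain of $k$-fold covers of consecutive curves, with all the genus at its two ends. In genus zero the contribution is $\hbar/(k^3cde)$ \cite{Mau}. At $\hbar=0$ the surface has the same weights $s,-s$ at every fixed point. By Mumford's relation, the two ends multiply the genus zero contribution by $H(k/s)H(-k/s)$, in the notation of Appendix A with $v=su$. By \eqref{eqn:HH},
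$$\sum_{g\geq0}u^{2g}N_{g,\beta}=\frac{\hbar u^3}{[kuc][kud][kue]}+O(\hbar^2).$$
In view of \eqref{eqn:coth} this is the required formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vertex}}
Given $E$ and $E'$, choose a triangle $T$ of height one over $E'$ with no side parallel to $E$. Its other two sides are primitive. By Proposition \ref{prop:A} the left side of \eqref{eqn:flop} vanishes for $D$. So $D(E*E')$ is a signed sum of two terms $D(E*E'')$ with $E''$ primitive. Repeat this with the roles of the two segments exchanged. We are reduced to Proposition \ref{prop:terminal}. \qed

\section{Examples}
\subsection{Double covers}
Let $G=\bZ_2$ act on $\bC^4$ by $-1$. The trivial cover accounts for the identity term of $\sI_G$. So the integral over the connected \'etale double covers is
$$\int\Lambda^U(\ep_1)\cdots\Lambda^U(\ep_4)\Lambda^1(\ep_5)=\frac{\zeta(3-2g)}4\big\{\sI(-q_1,-q_2,-q_3,-q_4,q_5)\big\}_{2g-2}.$$
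Here $E^U$ is the Hodge bundle of the Prym variety.

\subsection{Genus two}
Let $G=\bZ_r$, let $U$ be faithful, and let $V=U^a$ with $a$ prime to $r$. On the nontrivial covers $E^U$ and $E^V$ have rank one, and Mumford's relation gives $\lambda_1^{U^\vee}=\lambda_1^U$ and $(\lambda_1^U)^2=0$. For $\ep_2=\ep_4=0$ the degree three part of the integrand is $-\ep_1\ep_3\lambda_1\lambda_1^U\lambda_1^V$. So Theorem \ref{thm:vertex} gives
$$\int\lambda_1\lambda_1^U\lambda_1^V=\frac1{768\,r}\sum_{j=1}^{r-1}\Big(\csc^2\frac{\pi j}r-\csc^2\frac{\pi aj}r\Big)^2.$$
For $(r,a)=(5,2)$ the value is $1/300$.

This case can be checked directly. We have $\lambda_1^U\lambda_1^V=-\frac12(\lambda_1^U-\lambda_1^V)^2$. By Grothendieck-Riemann-Roch, $\lambda_1^U-\lambda_1^V$ is a sum over the nonseparating nodes of the coarse curve. A node with monodromy $j$ has coefficient $d_j=\frac12\big(B_2(\langle j/r\rangle)-B_2(\langle aj/r\rangle)\big)$. The integral is therefore $\frac{r^2}{48}\sum_jd_j^2$, which agrees with the formula above by Parseval's identity.

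\section{The Refined Invariants of Toric Calabi-Yau 3-Orbifolds}
We prove Theorem \ref{thm:rigid}. Let $E=[p,p']$ be a primitive segment parallel to no side of $\Pi$, and put $\Delta=E*\Pi$. Let $\psi$ be $1$ at $p'$ and $0$ at the other lattice points. It is affine on each facet. Extend the height function of $\cX$ by zero on $E$, and add a large positive or a large negative multiple of $\psi$. We obtain triangulations $\cT$ and $\cT'$ to which Theorem \ref{thm:flop} applies.

The triangulation $\cT$ refines the subdivision defined by $\psi$. The cells of this subdivision are $p*\Pi$ and some tetrahedra $E*E'$, with $E'$ a side of $\Pi$. Up to sign, $D_{p'}$ is the pull-back of an ample class on the toric variety of the subdivision. So a connected curve of degree zero on $D_{p'}$ lies in the open subset of $\cY_\cT$ given by one cell.

Consider the monomial of $F_g(\cT)$ determined by our refined invariant. It involves neither $t_p$ nor $t_{p'}$. Its support is not contained in a side $E'$, so no stable map contributing to it lies over $E*E'$. The open subset given by $p*\Pi$ is $\cX\times\bC$. Hence the coefficient of this monomial is the refined invariant at $(\eta-h_1p,h_1,h_2)$. In the same way its coefficient in $F_g(\cT')$ is the refined invariant at $(\eta-h_1p',h_1,h_2)$.

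So the invariant is a rational function of $\eta$ with period $h_1(p'-p)$. Two choices of $E$ show that it is independent of $\eta$. It therefore depends only on the weights $h_1$ and $-h_1-h_2$ of $\bC^2$.

The local $\cB\bZ_m$ gerbe is given by the parallelogram with vertices $(0,0)$, $(0,1)$, $(m,0)$, $(m,-1)$, cut along its horizontal diagonal. All four sides are primitive. So a support contained in a side forces $n=0$ and $\beta=0$. \qed

\appendix
\section{Two Cubic Hodge Integrals}
Let $c+d+e=0$. Sums and products over $w$ run over $c,d,e$. Put $\Theta_g=cde\,\Lambda^1(c)\Lambda^1(d)\Lambda^1(e)$ on $\Mbar_{g,n}$, and
\begin{align*}
H(\mu)&=1+\sum_{g\geq1}(-v^2)^g\mu^2\int_{\Mbar_{g,1}}\frac{\Theta_g}{1-\mu\psi_1},\\
H^\circ(\mu,\nu)&=\sum_{g\geq1}(-v^2)^g\int_{\Mbar_{g,2}}\frac{\Theta_g}{(1-\mu\psi_1)(1-\nu\psi_2)}.
\end{align*}

\begin{lemma}\label{lem:MV}
We have
\begin{equation}\label{eqn:HH}
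H(\mu)H(-\mu)=\prod_w\frac{v\mu w}{[v\mu w]}.
\end{equation}
Moreover $\mu H^\circ(\mu,-\mu)=\sum_wQ(\mu w)$ for some $Q\in\bQ[x][[v]]$ independent of the weights.
\end{lemma}
\begin{proof}
By homogeneity take $(c,d,e)=(1,\tau,-1-\tau)$. In this proof $[x]_v$ stands for $[vx]$.

The Mari\~no-Vafa formula \cite{LLZ,OP} identifies these series at positive integers $n_i$, up to factors independent of the genus, with the connected infinite wedge correlators
$$\Big\langle\prod_i\cE_{n_i}(vn_i\tau)\ \Gamma\Big\rangle,\qquad\Gamma=\exp\sum_{k>0}\frac{\alpha_{-k}}{k[k]_v}.$$
The relation $[\cE_n(z),\alpha_{-k}]=[kz]\,\cE_{n-k}(z)$ and the $q$-binomial theorem give
$$\Gamma^{-1}\cE_n(vx)\Gamma=\sum_{l\geq0}\ \prod_{j=0}^{l-1}\frac{[x+j]_v}{[j+1]_v}\ \cE_{n-l}(vx).$$
Also $\langle\cE_0(z)\rangle=1/[z]$, and $\langle\cE_k(z)\cE_{-k}(z')\rangle=[k(z+z')]/[z+z']$ for $k>0$. With $\phi(x)=\log([x]_v/vx)$ we obtain
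\begin{equation}\label{eqn:one}
\log H(n)=\sum_{j=1}^{n-1}\phi(n\tau+j)-\sum_{j=1}^n\phi(j)
\end{equation}
and
\begin{multline}\label{eqn:two}
\frac1{n+\nu}+H^\circ(n,\nu)=\frac{H(n)H(\nu)[n\tau]_v[\nu\tau]_v}{v^2n^2\nu^2\tau(1+\tau)}\\
\cdot\sum_{k=1}^n\frac{[k(n+\nu)\tau]_v}{[(n+\nu)\tau]_v}\prod_{j=0}^{k-1}\frac{[n-j]_v[\nu\tau+\nu+j]_v}{[n\tau+n-1-j]_v[\nu+1+j]_v}.
\end{multline}

For an even $f\in\bQ[x][[v]]$, let $\hat f$ be the odd element with
$$\hat f(x+1)-\hat f(x)=\tfrac12\big(f(x)+f(x+1)\big).$$
Then \eqref{eqn:one} reads
\begin{equation}\label{eqn:logH}
\log H(\mu)=-\sum_w\big(\hat\phi+\tfrac12\phi\big)(\mu w).
\end{equation}
This holds for all $\mu$ by polynomiality, and it gives \eqref{eqn:HH}.

Each $v$-coefficient of \eqref{eqn:two} is rational in $\nu$, so we may let $\nu\to-n$. Put $b(x)=v\ct(vx)$. By \eqref{eqn:HH}, the term $k=n-l$ with $0<l<n$ tends to
$$\frac{n-l}n\big(b(n\tau+l)-b(l)\big).$$
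The term $k=n$ carries the pole $1/(n+\nu)$. Its constant term is the logarithmic derivative of its product with $n+\nu$, namely
$$\frac{H'(-n)}{H(-n)}+\frac2n-\tau b(n\tau)-(1+\tau)\sum_{l=1}^nb(n\tau+l)+\sum_{l=1}^{n-1}b(l).$$
Add these, and put $f(x)=xb(x)-1$. We get
\begin{align*}
nH^\circ(n,-n)&=n\frac{H'(-n)}{H(-n)}+\sum_{l=1}^{n-1}f(l)-\sum_{l=0}^nf(n\tau+l)\\
&=n\frac{H'(-n)}{H(-n)}+\sum_w\big(\hat f-\tfrac12f\big)(nw).
\end{align*}
By \eqref{eqn:logH} the first term has the required form as well.
\end{proof}

\begin{lemma}\label{lem:first}
Let $G=1$, and take the weights $(s+\frac\hbar2,-s+\frac\hbar2,c,d,e-\hbar)$. Modulo multiples of $p_{2g-3}(c,d,e)$, the coefficient of $\hbar^1s^0$ in each of $F$ and $P_g$ is
$$\frac{\zeta(3-2g)}2\Big\{\frac1{[c][d][e]}\Big\}_{2g-3}.$$
\end{lemma}
\begin{proof}
By \eqref{eqn:coth}, the coefficient of $\hbar$ in $\sI$ is $([c][d][e])^{-1}-\ct'(s)\sum_w\ct(w)$. This proves the claim for $P_g$.

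In terms of the Chern character of the Hodge bundle,
$$\Lambda^1(s+\tfrac\hbar2)\Lambda^1(-s+\tfrac\hbar2)=(-s^2)^{g-1}\Big(1+\hbar\sum_{k\text{ odd}}k!\,\mathrm{ch}_k\,s^{-k-1}\Big)+O(\hbar^2).$$
So the coefficient for $F$ comes from $\mathrm{ch}_{2g-3}$. By Mumford's formula \cite{Mum} it equals
$$\frac{(-1)^g\zeta(3-2g)}{cde}\int_{\Mbar_g}\Theta_g\Big(\kappa_{2g-3}+\frac12\iota_*\sum_{i+j=2g-4}(-1)^i\psi^i\psi'^j\Big),$$
where $\iota$ is the gluing map onto the boundary. The $\kappa$ class and the separating nodes contribute to the integral $(-1)^g/2$ times the coefficient of $v^{2g}\mu^{2g}$ in $H(\mu)H(-\mu)$. By \eqref{eqn:HH} this gives the stated expression. At a nonseparating node $\Theta_g$ restricts to $cde\,\Theta_{g-1}$. So the remaining contribution is a multiple of the coefficient of $v^{2g-2}\mu^{2g-3}$ in $\mu H^\circ(\mu,-\mu)$. By Lemma \ref{lem:MV} it is a multiple of $p_{2g-3}$.
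\end{proof}

\end{document}
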